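# Die swell of a plane Stokes jet: existence without surface tension and the logarithmic law of separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady jet that a Newtonian liquid forms when it is extruded, without inertia or surface tension, from a channel with parallel no-slip walls. This is the plane die swell problem, a standard benchmark for free-surface computations. It has no small parameter. We prove that it has a solution, that the free surface is an analytic graph, and that the jet is strictly wider than the channel. To our knowledge this is the first existence theorem for the problem. We also determine the singularity at the lip. Michael argued in 1958, from separable solutions in a wedge, that the free surface must leave the wall tangentially, whereas experiments and computations show an angle. We prove tangential separation for every plane Stokes flow of finite Dirichlet integral, without assuming that the free surface has a tangent at the lip. For the jet that we construct, the slope at distance $r$ from the lip vanishes only like $2\pi/\ln(1/r)$, and the stress is of order $r^{-1/2}\ln^2 r$. The proofs use a conformal reformulation, several monotonicity properties of its Cauchy integrals, and the Schauder–Tychonoff theorem.

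## 1 Introduction

### 1.1 The problem

A viscous liquid that is pushed slowly out of a die forms a jet wider than the die. The effect is strongest for polymers, but it is present for Newtonian liquids [MG]. Since the work of Nickell, Tanner and Caswell [NTC] it has been a standard test for free-surface codes. For a plane creeping jet without surface tension the computed swell is about 19 per cent [GB].

The main difficulty is at the lip, where a no-slip wall meets a stress-free surface. Richardson [R2] solved a simplified version, the stick-slip problem, in which the free surface is held flat and the normal stress condition is dropped. Its stress is of order $r^{-1/2}$. Michael [M] imposed all the boundary conditions on separable solutions in a wedge, and found that the liquid must subtend an angle of exactly $180^\circ$. Observed and computed jets do not appear to obey this condition; see [TLB, O].

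We choose units in which the viscosity and the mean speed in the die are $1$ and the width of the die is $2\pi$. The die occupies $x>0$ and the liquid moves to the left. The fluid domain is
$$\Omega=\{(x,y):-h(x)<y<2\pi+h(x)\},\qquad h=0\ \text{ on }[0,\infty),$$
and $h$ is unknown on $(-\infty,0)$. With $\mathbb T=\nabla\mathbf u+(\nabla \mathbf u)^T-pI$, the problem is
$$
\begin{aligned}
\Delta\mathbf u-\nabla p=\mathbf 0,\quad \nabla\cdot\mathbf u&=0 &&\text{in }\Omega,\\
\mathbf u&=\mathbf 0&&\text{on the walls},\\
\mathbf u\cdot\mathbf n=0,\quad \mathbb T\mathbf n&=\mathbf 0&&\text{on the free surfaces},
\end{aligned}\tag{1.1}
$$
together with
$$
\begin{aligned}
&\mathbf u\to-\tfrac32\big(1-\pi^{-2}(y-\pi)^2\big)\mathbf e_1&&\text{as }x\to+\infty,\\
&\mathbf u\to-\chi^{-1}\mathbf e_1,\quad p\to0,\quad h\to\pi(\chi-1)&&\text{as }x\to-\infty .
\end{aligned}\tag{1.2}
$$
The limits are uniform in $y$. The swell ratio $\chi$ is one of the unknowns.

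### 1.2 The main results

We write $z=x+iy$ and $\ell=\ln(1/|x|)$.

**Theorem 1.1 (Main theorem).** *The problem (1.1)–(1.2) has a solution, symmetric about $y=\pi$, with the following properties.*

1. *(Regularity) The function $h$ is $C^1$ on $\mathbb R$ and real-analytic on $(-\infty,0)$. The flow is analytic up to the boundary away from the two lips, and $\nabla \mathbf u$ and $p$ are square integrable near them.*
2. *(Swelling) We have $h(x)>0$ for all $x<0$, and $1<\chi\le\sqrt\pi$.*
3. *(The lip) There are $c\in\mathbb R$ and $K>0$ such that, as $x\uparrow0$ along the lower free surface,*
$$h(x)=\frac{2\pi|x|}{\ell-4\ln\ell+c+o(1)},\qquad h'(x)\sim-\frac{2\pi}{\ell},\qquad |\mathbf u|\sim K|x|^{1/2}\ell^2,\qquad p\sim-K|x|^{-1/2}\ell^2 .$$
*Throughout the fluid near the lip, $|\nabla\mathbf u|+|p|=O(|z|^{-1/2}\ln^2|z|)$.*

The second theorem is local. It applies to any flow that leaves a flat wall, however the flow is driven.

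**Theorem 1.2 (Separation).** *Let $\Omega$ be a Jordan domain contained in a sector $\{0<\arg z<2\pi-\gamma\}$, with $\gamma>0$. Suppose that $\partial\Omega$ contains a wall $[0,R]$ and a Jordan arc $\Gamma$ that starts at $0$, meets the wall only there, and is smooth away from $0$. Let $(\mathbf u,p)$ be smooth up to $(0,R)$ and $\Gamma\setminus\{0\}$ and satisfy (1.1) with free surface $\Gamma$. Assume that $\nabla\mathbf u\in L^2(\Omega)$ and $\mathbf u\not\equiv\mathbf 0$.*

*Then near $0$ the arc $\Gamma$ is a $C^1$ graph $y=-h(x)$, $x\le0$, with $h'(0)=0$. Exactly one of the following holds.*

- *(a) $h\equiv0$.*
- *(b) $h(x)\sim c|x|^{M+1}$ for some $c\ne0$ and some integer $M\geq1$.*
- *(c) For some odd integer $k\ge1$ and some $c\in\mathbb R$,*
$$h(x)=\frac{2\pi|x|}{k\ell-4\ln\ell+c+o(1)}.$$

### 1.3 Comments and related work

Theorem 1.2 proves Michael's condition without his assumptions of a limiting wedge and a separable leading term. Theorem 1.1 shows how weakly the condition constrains the visible shape of the jet. At $|x|=10^{-13}$ the leading term $2\pi/\ell$ of the slope still corresponds to about $12^\circ$. The free surface is $C^{1,\nu}$ for no $\nu>0$, and the stick-slip singularity is not the leading term of the stress.

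Tanner, Lam and Bush [TLB] addressed the discrepancy between Michael's condition and the observed angle by rounding the lip. Schultz and Gervasio [SG], Salamon, Bornside, Armstrong and Brown [SBAB], and Owens [O] studied how surface tension changes the local balance. These works are formal or numerical, and we are not aware of an earlier statement of the law (c). The plane jet has also been computed by conformal mapping [VSK].

The existence theorems known to us for steady viscous flows with an attached free surface, such as those of Jean [J] and of Rivkind and Solonnikov [RS], use surface tension and a smallness condition. Surface tension makes the normal stress balance an elliptic equation for the free surface, and smallness permits a perturbation argument. Neither is available in (1.1).

The holomorphic form of the free-surface conditions that we use goes back to Garabedian [G] and Richardson [R1]. The use of a fixed point theorem for the conformal map of a free-boundary flow goes back to Leray's work on inviscid wakes [L]. Passing from a corner to a strip to obtain expansions is the method of Kondrat'ev [K].

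We do not prove uniqueness, and we do not treat round dies or inertia.

### 1.4 Method and structure of the paper

Section 2 represents the flow by two holomorphic functions $\Phi$ and $W$ adapted to the wall. If $Z$ is a conformal parametrisation of the fluid domain, then $W/Z'$ is real on the wall and imaginary on the free surface, whatever the shape of the latter. Both theorems rest on this observation.

Section 3 is the corner analysis. It shows that $x/y$ extends holomorphically from the free surface, and that the imaginary part of the extension on the wall is generated by a positive function. This forces $|x/y|\to\infty$, and iterating a Cauchy integral gives the expansions.

Section 4 solves a regularised problem. We truncate a fixed point map so that it preserves a compact convex set, and then show that no truncation is active at a fixed point. Section 5 removes the regularisation and identifies the behaviour at infinity. An appendix lists the classical facts that we use.

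## 2 The problem and its reformulation

### 2.1 Holomorphic representation

We identify vectors with complex numbers and write $\mathbf u=(\psi_y,-\psi_x)$.

**Lemma 2.1 (Representation).** *In a simply connected domain, the Stokes flows are exactly those given by*
$$\psi=\operatorname{Im}W-y\operatorname{Re}\Phi,\qquad u_1-iu_2=W_z-\operatorname{Re}\Phi-iy\Phi_z,\qquad p=2\operatorname{Re}\Phi_z,\tag{2.1}$$
*with $\Phi$ and $W$ holomorphic. The free-surface conditions hold on a smooth arc $\Gamma$ if and only if $\Phi$ and $W$ can be chosen so that*
$$W=iy\Phi\quad\text{and}\quad\Phi\text{ is tangent to }\Gamma.\tag{2.2}$$
*In that case $\psi=0$ and $\mathbf u=-\Phi$ on $\Gamma$. On a wall in $\{y=0\}$, the conditions $\psi=0$ and $\mathbf u=\mathbf 0$ read*
$$\operatorname{Im}W=0,\qquad W_z=\operatorname{Re}\Phi.\tag{2.3}$$

*Proof.* The Stokes equations say that $p+i\Delta\psi$ is holomorphic. Call it $2\Phi_z$. Then $\psi+y\operatorname{Re}\Phi$ is harmonic, which gives (2.1), and (2.3) follows.

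Let $\mathcal A=\operatorname{Re}W+y\operatorname{Im}\Phi$. Differentiating (2.1) gives
$$\mathcal A+i\psi=W-iy\Phi,\qquad \nabla\mathcal A=\mathbf u+\Phi,\qquad \mathbb T=-2\begin{pmatrix}\mathcal A_{yy}&-\mathcal A_{xy}\\-\mathcal A_{xy}&\mathcal A_{xx}\end{pmatrix}.$$
So the free-surface conditions say that $\psi$ and $\nabla \mathcal A$ are constant on $\Gamma$. Replacing $(\Phi,W)$ by $(\Phi+c_1,W+z\operatorname{Re}c_1+c_2)$ does not change the flow. It adds an arbitrary affine function to $\mathcal A$ and an arbitrary constant to $\psi$. We can therefore arrange that $\psi$, $\mathcal A$ and $\nabla\mathcal A$ vanish on $\Gamma$, which gives (2.2).

Conversely, (2.2) gives $\mathcal A=\psi=0$ on $\Gamma$. Then $\nabla\mathcal A=\mathbf u+\Phi$ is both normal and tangent to $\Gamma$, so it vanishes. ∎

### 2.2 Fixed domain formulation

We seek the half $\Omega\cap\{y<\pi\}$ as the image of the strip $S=\{0<\operatorname{Im}\zeta<\pi\}$ under a conformal map $Z$ with $Z(0)=0$. We use the coordinates
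$$r=e^\zeta-1,\qquad m=\sqrt{\frac r{1+r}},\qquad \xi=-r,\qquad q=1-\frac1\xi .$$
Here $r$ ranges over the upper half-plane and $m$ over the first quadrant. The boundary has three parts.

| part | $\zeta$ | $r$ | $m$ |
|---|---|---|---|
| wall | $\zeta>0$ | $r>0$ | $0<m<1$ |
| free side | $\zeta<0$ | $0<\xi<1$ | $m=i\mu$, $\mu=\sqrt{\xi/(1-\xi)}$ |
| axis | $\operatorname{Im}\zeta=\pi$ | $\xi>1$ | $m=q^{-1/2}$, $0<q<1$ |

A function keeps its name in all these coordinates. In this subsection and in Sections 4 and 5, a prime denotes $d/d\zeta$. For a function on the axis we write
$$\langle f\rangle=\int_0^1 f\,\frac{dq}{2\sqrt q}.$$

**Definition 2.2 (Admissible pairs).** A pair $(\alpha,\eta)$ is admissible if:

- $\alpha\not\equiv0$ is a nonnegative, nondecreasing function on the wall, with $\alpha=O(1+\zeta^2)$;
- $\eta$ is a bounded, nonnegative function on the free side, with $\int_0^1\eta\,\xi^{-2}d\xi\le\pi$.

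To an admissible pair we associate
$$a=\frac{\sqrt{-r}}\pi\int_0^\infty\frac{\alpha(\rho)\,d\rho}{\sqrt\rho\,(\rho-r)},\qquad Z=\zeta-\frac r\pi\int_0^1\frac{\eta(\xi)\,d\xi}{\xi(\xi+r)},\qquad D=Z',\tag{2.4}$$
where $\rho$ is the coordinate $r$ on the wall. The functions $a$ and $D$ are positive on the axis, and we define
$$Q=\frac{\langle a\rangle}{\langle 1/D\rangle},\qquad \beta=\pi\Big(a-\frac QD\Big)\ \text{ on the axis},\qquad b=\frac2\pi\Big\langle\frac{m\,\beta}{1-m^2q}\Big\rangle.\tag{2.5}$$
In the last formula $m$ is a parameter and the mean is taken in $q$. Thus $\langle\beta\rangle=0$, and $b=\pi^{-1}\int_{-1}^1\beta(\nu^2)(m^{-1}-\nu)^{-1}d\nu$. By the Plemelj formulae:

- On the wall, $\operatorname{Re}a=\alpha$, and $Z$ and $b$ are real.
- On the free side, $a$ is positive, $\operatorname{Im}Z=-\eta$, and $b$ is imaginary.
- On the axis, $\operatorname{Im}Z=\pi$ and $\operatorname{Im}b=\beta$.

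**System 2.3 (Die swell on the strip).** Find an admissible pair such that
$$\eta=-\frac{\operatorname{Im}b}{a}\ \text{ on the free side},\qquad\quad \alpha=A:=\frac{(bD)'}{D^2}\ \text{ on the wall}.\tag{2.6}$$

Suppose that (2.6) holds and $Z$ is univalent. Then
$$\Phi=aD,\qquad W=bD\tag{2.7}$$
satisfy (2.2) and (2.3). On the axis both $\Phi$ and $W-i\pi(\Phi-Q)$ are real, and
$$\psi+\pi Q=\operatorname{Im}\big(W-i\pi(\Phi-Q)\big)-(y-\pi)\operatorname{Re}\Phi .$$
By reflection the flow therefore extends symmetrically across the axis. Its mean speed in the die is $Q$.

## 3 Corner expansions at the lip

In this section $\Omega$ and $\Gamma$ are as in Theorem 1.2. Let $Z(w)$ map an upper half-disc conformally onto a neighbourhood of the lip in $\Omega$, with $Z(0)=0$. The positive radius goes to the wall and the negative radius to $\Gamma$. Away from $w=0$, the map is smooth up to these radii and has nonzero derivative.

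We call a holomorphic function *tempered* if it is $O((\operatorname{Im}w)^{-j})$ near $0$ for some $j$. Primitives of tempered functions are tempered, and so are $Z_w^{\pm1}$, by Koebe's distortion theorem. We put $w=-e^{-s}$ with $s=t+i\tau$. After rescaling $w$, we work in the half-strip $t\ge0$, $0\le\tau\le\pi$. The free surface is $\tau=0$ and the wall is $\tau=\pi$.

Until Subsection 3.3 we assume only that $\Phi$ and $W\not\equiv0$ are tempered, are smooth up to the boundary away from the lip, and satisfy (2.2) and (2.3).

### 3.1 A normal form

**Lemma 3.1 (Normal form).** *There are $\kappa\in\mathbb Z+\frac12$ and a real $c\neq0$ such that $W/Z_w=cw^{\kappa+1}(1+O(w))$. After a real-analytic change of the coordinate $w$, and multiplication of the flow by a real constant,*
$$W=ie^{-\kappa s}Z_s.\tag{3.1}$$

*Proof.* By (2.2) and (2.3), the tempered function $W/(\sqrt w\,Z_w)$ is real on both radii. By Lemma A.1 it is meromorphic at $0$, which gives the first claim.

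Define $\tilde w=w(1+O(w))$ by $\tilde w^{-\kappa}=-c\kappa\int (Z_w/W)\,dw$, integrating the series term by term. No logarithm occurs, because the exponents are half-integers. Then $W=c\tilde w^{\kappa+1}Z_{\tilde w}$, which is (3.1) up to a real factor. ∎

Let $\vartheta=\arg Z\in[0,2\pi-\gamma]$, and define
$$B=\frac{iZ\Phi}{W}-i,\qquad\quad n(t)=-\frac{Z}{Z_s}(t+i\pi).$$
By (3.1), $B$ is holomorphic and tempered. On the free surface $W=iy\Phi$ does not vanish, and so
$$B(t)=\frac xy=\cot\vartheta(t).\tag{3.2}$$
On the wall, (2.3) and (3.1) give
$$\operatorname{Im}B(t+i\pi)=\frac{ZW_z}{W}-1=\frac Z{Z_s}\Big(\frac{Z_{ss}}{Z_s}-\kappa\Big)-1=\kappa n+n_t.\tag{3.3}$$

The function $\vartheta$ is bounded, positive and harmonic, and it vanishes on the wall. There $1/n=-\vartheta_\tau$. With the kernel $P$ of (A.1), we obtain
$$\frac1{n(t)}=\int_0^\infty P(t-t')\vartheta(t')\,dt'+O(e^{-t}).\tag{3.4}$$
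The error comes from a bounded harmonic function that vanishes on both long sides of the half-strip, so (3.4) may be differentiated. Comparing $\vartheta$ with a small multiple of $e^{-t}\sin\tau$ bounds $1/n$ from below. Hence
$$c\le n(t)\le Ce^t.\tag{3.5}$$

### 3.2 The expansions

**Lemma 3.2 (Growth of $B$).** *Let $\kappa>0$ and $j\ge0$. If $n(t)\ge ct^j$ for large $t$, then $|B(t)|\ge c't^{j+1}$ for large $t$.*

*Proof.* Let $Y$ be a holomorphic solution of $Y_s+\kappa Y=B$ that is real for $\tau=0$. It is tempered. By (3.3), $\operatorname{Im}Y-n$ is a multiple of $e^{-\kappa t}$ on the wall. Since $e^{-\kappa s}$ is imaginary there, we can add a real multiple of it to $Y$ and obtain $\operatorname{Im}Y=n$.

Put $\omega=e^s$ and
$$J(\omega)=\frac{\omega^2}\pi\int_1^\infty\frac{n(\ln\rho)\,d\rho}{\rho^2(\rho+\omega)}.$$
The integral converges by (3.5). The sum $Y+J$ is tempered and is real on both sides. By Lemma A.1 it is a polynomial in $\omega$ plus a function holomorphic at infinity. For a large integer $I$ and real $\omega\to\infty$, it follows that
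$$|\partial_\omega^IY|\ge\frac{I!}\pi\int_1^\infty\frac{n(\ln\rho)\,d\rho}{(\rho+\omega)^{I+1}}-O(\omega^{-I-1})\ge c(\ln\omega)^j\omega^{-I}.$$

Suppose that a real function $f$ satisfies $|f_\omega|\ge c(\ln\omega)^j\omega^{-l}$ for large $\omega$, with $l\ge2$. Then $f$ is eventually monotone and has a limit, possibly infinite. If the limit is zero, integration from infinity gives $|f|\ge c'(\ln \omega)^j\omega^{1-l}$. If it is not zero, the same bound is immediate.

Applying this repeatedly, we find $|Y_t|=\omega|Y_\omega|\ge ct^j$. So $Y$ eventually has the sign of $Y_t$, and $|Y|\ge c't^{j+1}$. Since $\kappa>0$, the two terms of $B=Y_t+\kappa Y$ cannot cancel. ∎

**Proposition 3.3 (Expansions).** *If $\kappa>0$, then $\Gamma$ is a $C^1$ graph near $0$ with $h'(0)=0$, and (b) or (c) of Theorem 1.2 holds.*

*In case (b), $|\Phi/Z_w|\sim C|w|^{\kappa-M}$ on $\Gamma$, with $C>0$.*

*In case (c), $k=2\kappa$ and $h'\sim-2\pi/(k\ell)$. Moreover, uniformly as $z\to0$ in $\overline\Omega$,*
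$$|\Phi|\sim K|z|^\kappa\ln^2|z|,\qquad \Phi_z\sim\frac{\kappa\Phi}z,\qquad |\nabla\mathbf u|+|p|=O(|z|^{\kappa-1}\ln^2|z|),\tag{3.6}$$
*with $K>0$.*

*Proof.* *Step 1: the angle.* By (3.2), (3.5) and Lemma 3.2, $|\cot\vartheta(t)|\ge ct$. So $\vartheta(t)$ tends to $0$ or to $\pi$.

Suppose that it tends to $0$. Then $\vartheta=O(1/t)$, and (3.4) gives $n\ge ct$. Lemma 3.2 now gives $\vartheta=O(t^{-2})$. By (3.4), $1/n=-\partial_t\ln Z(t+i\pi)$ is integrable, which contradicts $Z\to0$.

Hence $\varphi:=\vartheta(t)-\pi=O(1/t)$. By (3.4), $n-1$ and all its derivatives are $O(1/t)$.

*Step 2: a representation.* Let $g=\kappa n+n_t$. The integral term below is real on the free surface and has imaginary part $g$ on the wall. So (3.3) and Lemma A.1 give
$$B(s)=\sum_{j=0}^MB_je^{js}+\frac1\pi\int_0^\infty\frac{g(t')\,dt'}{1+e^{t'-s}}+O(e^{-t}),\tag{3.7}$$
with real $B_j$, and with $B_M\ne0$ if $M\ge1$. In the closed half-strip the integral term is $\kappa s/\pi+O(\ln t)$, and its derivatives are bounded.

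Since $\tan\varphi=1/B$, all derivatives of $\varphi$ tend to zero. Therefore $\vartheta-(\pi-\tau)$ and $Z_s/Z+1$ tend to zero with all their derivatives, uniformly in $\tau$. In particular $\Gamma$ is a $C^1$ graph with a horizontal tangent at $0$, and
$$h=\frac{|x|}{B(t)},\qquad \ell=\int_0^t\frac{dt'}{n(t')}+c+o(1),\qquad \Phi=(B+i)e^{-\kappa s}\frac{Z_s}Z .\tag{3.8}$$

*Step 3: the case $M\ge1$.* Here $\varphi=O(e^{-t})$. By (3.4), $1/n-1$ is integrable, so $|x|\sim ce^{-t}$. Since $B\sim B_Me^{Mt}$, (3.8) gives (b) and the claim on $\Phi/Z_w$.

*Step 4: the case $M=0$.* Here $\varphi=\pi/(\kappa t)+O(t^{-2}\ln t)$. Since $\int P=1/\pi$, (3.4) and its derivative give
$$\frac1n=1+\frac1{\kappa t}+O\Big(\frac{\ln t}{t^2}\Big),\qquad g=\kappa-\frac1t+O\Big(\frac{\ln t}{t^2}\Big).$$
Inserting this in (3.7) and (3.8) yields
$$\pi B(t)=\kappa t-\ln t+c_1+o(1),\qquad \ell=t+\kappa^{-1}\ln t+c_2+o(1).$$
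Thus $\pi B=\kappa\ell-2\ln\ell+c_3+o(1)$, which is (c) with $k=2\kappa$. As $B_t$ is bounded, $h'\sim-1/B$.

Finally, $e^{-\kappa t}\sim c|Z|^\kappa\ln(1/|Z|)$. So (3.6) follows from (3.8), (3.1) and (2.1). ∎

### 3.3 Proof of Theorem 1.2

Choose $\Phi$ and $W$ so that (2.2) holds. We check the standing assumptions of this section, and then show that $\kappa>0$.

The functions $\mathbf u\circ Z$ and $Z$ have finite Dirichlet integral on the half-strip, and the first vanishes for $\tau=\pi$. So $\sup_\tau|\mathbf u\circ Z|$ and $\int_0^\pi|Z_s|\,d\tau$ are square integrable in $t$. Their product bounds the flux between $\Gamma$ and the wall, which does not depend on $t$. This flux is therefore zero, and (2.3) holds.

Let $d$ be the distance to $\partial\Omega$. Interior estimates give $|\nabla\mathbf u|\le C/d$. They also give $|\Phi_{zz}|\le C/d^2$, since $2\operatorname{Im}\Phi_z=\Delta\psi\in L^2$. By Koebe's theorems $d\ge c(\operatorname{Im}w)^2$. Integrating and using (2.1), we see that $\Phi$ and $W$ are tempered.

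If $W\equiv0$, then $y\Phi=0$ on $\Gamma$. Since $\mathbf u\not\equiv\mathbf 0$, the function $\Phi$ vanishes on no subarc, and (a) holds.

Otherwise Lemma 3.1 applies, and on $\Gamma$ we have
$$|\mathbf u|=\frac{|W|}{|y|}\ge e^{-\kappa t}\Big|\frac{Z_s}Z\Big| .$$
If $\kappa<0$, this makes $|Z_s/Z|$ integrable in $t$, which contradicts $Z\to0$. So $\kappa>0$, and Proposition 3.3 completes the proof. ∎

## 4 Existence for the regularised system

We return to the notation of Subsection 2.2. For an admissible pair, let $a_*$ be the value of $a$ at $r=-1$, that is, at downstream infinity. Put $\Lambda=Q/a_*$.

### 4.1 Three monotonicity lemmas

**Lemma 4.1 (Elementary bounds).** *Every admissible pair has the following properties.*

1. *For $\xi>0$, the function $a$ is nondecreasing in $\xi$ and at least $\alpha(0+)$, while $a/\sqrt\xi$ is nonincreasing. On the axis $a$ is convex in $q$.*
2. *On the wall $D$ increases from $D(0)=1-\pi^{-1}\int\eta\xi^{-2}d\xi$ to $1$. On the axis $1\le D\le1/q$. Consequently $a_*\le Q\le3\langle a\rangle$.*
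3. *On the free side, $-\operatorname{Im}b\le\pi(Q-a_*)\xi^{3/2}$ and $-\operatorname{Im}b/a\le\pi(\Lambda-1)\xi$.*

*Proof.* (1) The claim on $a/\sqrt\xi$ is clear from (2.4). Integration by parts gives
$$a=\alpha(0+)+\frac2\pi\int_{(0,\infty)}\arctan\sqrt{\xi/\rho}\;d\alpha(\rho).$$
On the axis the integrand equals $\frac\pi2-\arctan\sqrt{\rho(1-q)}$, which is convex in $q$.

(2) We have $D=1-\pi^{-1}\int_0^1\eta\,(1+r)(\xi+r)^{-2}d\xi$, and the kernel decreases in $r>0$. With $\sigma=1/\xi-1$ as the variable of integration, we obtain on the axis
$$D=1+\frac{q(1-q)}\pi\int_0^\infty\frac{\eta\,d\sigma}{(q+\sigma)^2},\qquad\text{where}\qquad\frac1\pi\int_0^\infty\eta\,d\sigma\le1.\tag{4.1}$$
This gives $1\le D\le1/q$. The bounds on $Q$ follow, since $\langle q\rangle=1/3$.

(3) We have $-\beta\le\pi(Q-a_*)$ and $\langle\beta\rangle=0$. Hence
$$-\operatorname{Im}b=\frac2\pi\Big\langle-\beta\Big(\frac\mu{1+\mu^2q}-\frac\mu{1+\mu^2}\Big)\Big\rangle\le2(Q-a_*)\Big(\arctan\mu-\frac\mu{1+\mu^2}\Big).$$
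The last bracket equals $\int_0^\xi\sqrt{\nu/(1-\nu)}\,d\nu$. Its quotient by $\xi^{3/2}$ increases to $\pi/2$ as $\xi\to1$. This proves the first bound, and the second follows from $a\ge a_*\sqrt\xi$. ∎

The next lemma controls the sign of $\beta$ without assuming that the free surface is monotone. It uses both the pointwise bound and the integral bound on $\eta$.

**Lemma 4.2 (Monotonicity on the axis).** *If an admissible pair satisfies $\eta\le\pi(\Lambda-1)$, then $\beta/q$ is nondecreasing in $q$.*

*Proof.* We have
$$\frac\beta{\pi q}=\frac{a-a_*}q-a_*\,\frac{\Lambda/D-1}q .$$
The first quotient is nondecreasing, by convexity. The second is nonincreasing if
$$-qD_q\le\frac{D(\Lambda-D)}\Lambda.\tag{4.2}$$
This is trivial for $\Lambda=1$, so let $\Lambda>1$.

Fix $q$, and put $f=\eta/\pi\in[0,\Lambda-1]$ and $\theta=\sigma/(q+\sigma)$. We differentiate (4.1) in $q$ and then change variables, which gives
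$$D=1+(1-q)\int_0^1f\,d\theta,\qquad -qD_q=\int_0^1f\,\big(1-2(1-q)\theta\big)\,d\theta,\qquad \int_0^1\frac{qf\,d\theta}{(1-\theta)^2}\le1 .$$
Define $\theta_0$ by $\int_0^1f\,d\theta=(\Lambda-1)\theta_0$. The weight in the second integral decreases, and that in the third increases. So replacing $f$ by $(\Lambda-1)\mathbf 1_{(0,\theta_0)}$ increases the second integral and decreases the third. Therefore
$$-qD_q\le(\Lambda-1)\theta_0\big(1-(1-q)\theta_0\big)=\theta_0(\Lambda-D),\qquad\quad \frac{(\Lambda-1)q\theta_0}{1-\theta_0}\le1 .$$
The last inequality is equivalent to $\Lambda\theta_0\le D$. Since $D\le\Lambda$, (4.2) follows. ∎

**Lemma 4.3 (Monotonicity on the wall).** *Suppose that $\beta/q$ is nondecreasing.*

1. *On the free side $-\operatorname{Im}b\ge0$. For $|m|<1$ we have $b=\sum_{j\ge1}c_jm^{2j+1}$, where $(j+1)c_j$ is nonnegative and nondecreasing in $j$. If $\beta\not\equiv0$, then $-\operatorname{Im}b>0$ and $c_1>0$.*
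2. *If in addition $\operatorname{Re}D>0$ in $S$, then $A$ is nonnegative and nondecreasing. Moreover, $D\ge m$ on the wall and $D\le q^{-1/2}$ on the axis.*

*Proof.* (1) Let $F=\beta/\sqrt q$ and $T(q)=\int_q^1F$, so that $T(0)=T(1)=0$. There is $q_0$ such that $F\le0$ on $(0,q_0)$, while $F$ is nonnegative and nondecreasing on $(q_0,1)$. Considering the two intervals separately, we see that $T/(1-q)$ is nonnegative and nondecreasing.

Integration by parts in (2.5) gives $c_0=0$ and
$$-\operatorname{Im}b=\frac1\pi\int_0^1\frac{\mu^3\,T\,dq}{(1+\mu^2q)^2},\qquad (j+1)c_j=\frac1\pi\int_0^1\frac{T}{1-q}\;j(j+1)q^{j-1}(1-q)\,dq .$$
The functions $j(j+1)q^{j-1}(1-q)$ are probability densities, and the ratio of each to its predecessor increases in $q$. So the mean of a nondecreasing function increases with $j$. This proves (1).

(2) Since $b$, $b'$ and $D'$ are nonnegative on the wall, so is $A$. Let $N=1/D$. Then $A=b'N-bN'$ and
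$$A'=b''N-bN''.$$

As functions of $m$, both $D$ and $N$ extend by reflection to the right half-plane, with positive real part. The singularity at $m=1$ is removable, with value $1$. So both have the representation (A.2). In particular $D/m$ is nonincreasing on $(0,\infty)$, which gives the two bounds on $D$.

Put $v=m^2$, so that $\partial_\zeta=(1-v)\partial_v$. For $N_\sigma=\sqrt v/(v+\sigma)$ and $\theta=v/(v+\sigma)\in[0,1]$, a computation gives
$$\frac{N_\sigma''}{N_\sigma}=\frac{1-v}{v^2}\Big[(1-v)\big(2\theta^2-\theta-\tfrac14\big)+v\big(\theta-\tfrac12\big)\Big].$$
This is largest at $\theta=1$, that is, for $N_0=1/m$. By (A.2), $N''/N\le N_0''/N_0$ on the wall.

On the other hand,
$$b'N_0-bN_0'=\frac{(mb)'}{m^2}=\sum_{j\ge1}\big((j+1)c_j-jc_{j-1}\big)v^{j-1}$$
is nondecreasing by (1). So $b''\ge bN_0''/N_0\ge bN''/N$, and $A'\ge0$. ∎

### 4.2 The fixed point

We regularise at the lip by adding a constant $\delta$ to $\alpha$, and upstream by prescribing $\alpha$ for $\zeta\ge L$.

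**Proposition 4.4 (The regularised system).** *Let $0<\delta<1$ and $L\ge1$. There is an admissible pair with $\alpha=1$ for $\zeta\ge L$ such that*
$$\eta=-\operatorname{Im}b/a\ \text{ on the free side},\qquad\quad\alpha=\delta+A\ \text{ for }0<\zeta<L.$$
*For this pair $\beta/q$ is nondecreasing, $\operatorname{Re}D>0$ in $S$, and*
$$-\frac{d}{d\xi}\operatorname{Re}Z\ge\frac4{15}\sqrt\xi\quad\text{on the free side}.\tag{4.3}$$

*Proof.* Step 1 solves a truncated problem. Step 2 shows that its free surface is a graph, and Steps 3 and 4 remove the truncations.

*Step 1: the truncated problem.* Let $\epsilon\in(0,1)$, to be fixed in Step 4. Let $\mathcal K$ be the set of pairs with $\alpha$ nondecreasing and
$$\delta\le\alpha\le1,\qquad\alpha=1\ \text{ for }\zeta\ge L,\qquad0\le\eta\le\frac{3\pi}\delta\xi^{3/2},\qquad D(0)\ge\epsilon .$$
It is convex, compact and metrisable for the $L^1(0,L)$ topology in $\alpha$ and the weak $L^2(0,1)$ topology in $\eta$.

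Given a pair in $\mathcal K$, put
$$\eta_1=\Big(-\frac{\operatorname{Im}b}a\Big)_+,\qquad\lambda=\min\Big\{1,\frac{\pi(1-\epsilon)}{\int\eta_1\xi^{-2}d\xi}\Big\}.$$
Define a new pair by
$$\tilde\eta=\lambda\eta_1,\qquad\quad\tilde\alpha(\zeta)=\min\Big\{1,\ \delta+\sup_{(0,\zeta]}A_+\Big\}\ \text{ for }\zeta<L,$$
and $\tilde\alpha=1$ for $\zeta\ge L$. On $\mathcal K$ we have $\delta\le a\le1$ for $\xi>0$, and so $Q\le3$ and $|\beta|\le3\pi$. By Lemma 4.1(3), the new pair lies in $\mathcal K$.

This map is continuous. Along a convergent sequence, $a$, $D$, $Q$, $\beta$ and $b$ converge by dominated convergence. Hence so do $\eta_1$ and $\lambda$, and $A$ converges locally uniformly on the wall. Near $\zeta=0$ we have $b=O(\zeta^{3/2})$, $b'=O(\zeta^{1/2})$, $D'=O(\zeta^{-1/2})$ and $D\ge\epsilon$, uniformly on $\mathcal K$. So $A=O(\zeta^{1/2})$, and $A$ converges uniformly on $(0,L]$.

The Schauder–Tychonoff theorem gives a fixed point. By Lemma 4.1(3) it satisfies the hypothesis of Lemma 4.2. So $\beta/q$ is nondecreasing, and Lemma 4.3(1) gives
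$$\eta=-\lambda\operatorname{Im}b/a\ \text{ on the free side},\qquad b\ge0\ \text{ on the wall}.$$

*Step 2: the free surface is a graph.* Let $X=Za-\lambda b$. On the free side $X$ is real and equals $a\operatorname{Re}Z$. On the axis $\operatorname{Im}X=\pi a-\lambda\beta\ge0$. We claim that $\operatorname{Re}X=Z\alpha-\lambda b\ge0$ on the wall.

If $\alpha(\zeta)<1$, then $A\le\alpha(\zeta)-\delta$ on $(0,\zeta]$. Since $D$ is nondecreasing,
$$bD=\int_0^\zeta AD^2\le(\alpha-\delta)DZ.$$
Thus
$$\operatorname{Re}X\ge\delta Z\qquad\text{wherever }\alpha<1.\tag{4.4}$$

If $\alpha(\zeta)=1$, we need $Z\ge\lambda b$. Let $f(\xi)$ be the boundary value of $\operatorname{Im}(Z-\lambda b)$. It equals $-(1-a)\eta\le0$ for $\xi<1$, and $\pi-\lambda\beta\ge0$ for $\xi>1$. We have
$$Z-\lambda b=\frac r\pi\int_0^\infty\frac{f(\xi)}{\xi^2}\,\frac{\xi}{\xi+r}\,d\xi,$$
because both sides have the same bounded imaginary part and vanish at $r=0$. Dividing by $r$ and letting $r\downarrow0$ gives $\pi^{-1}\int f\xi^{-2}d\xi=D(0)$. For $r>0$, the difference $\xi/(\xi+r)-1/(1+r)$ has the sign of $\xi-1$, as $f$ does. Hence $Z-\lambda b\ge rD(0)/(1+r)\ge0$, and the claim is proved.

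It follows that $H=X/\sqrt{-r}$ has nonnegative imaginary part on the whole real $r$-axis, and is real on the free side. The functions $\operatorname{Im}Z$, $\operatorname{Im}b$ and $\operatorname{Re}a$ are bounded. So $H$ lies in the Hardy class $\mathcal H^1$, and $\operatorname{Im}H$ is the Poisson integral of its boundary values (see the appendix).

From (2.4), (2.5) and the bounds defining $\mathcal K$, we have at $r=i\nu$, for $0<\nu<1/2$,
$$|Z|\le D(0)\nu+C\delta^{-1}\nu^{3/2},\qquad |a|\le C,\qquad |b|\le C\nu^{3/2}.$$
Consequently, with an absolute constant $C$,
$$|H(i\nu)|\le C\big(D(0)\nu^{1/2}+\delta^{-1}\nu\big).\tag{4.5}$$
So $H(i\nu)\to0$. Moreover $\operatorname{Im}H(\rho)\le Z/\sqrt\rho\le\sqrt\rho$ for $\rho>0$. Therefore
$$H(r)=\frac r\pi\int_{\mathbb R\setminus(-1,0)}\frac{\operatorname{Im}H(\rho)\,d\rho}{\rho(\rho-r)}.\tag{4.6}$$

By (4.6), $-H$ is nonnegative and nondecreasing in $\xi$ on the free side. By Lemma 4.1(1), the same is true of $-\operatorname{Re}Z=-H\sqrt\xi/a$. Hence $\operatorname{Re}Z$ is nondecreasing in $\operatorname{Re}\zeta$ along both boundary lines of $S$.

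For $\zeta_0>0$, the function $Z(\zeta+\zeta_0)-Z(\zeta)$ has bounded imaginary part, and its real part is nonnegative on the boundary. Its real part is therefore nonnegative in $S$. Letting $\zeta_0\to0$ gives $\operatorname{Re}D\ge0$. The strong maximum principle makes this strict.

*Step 3: the truncation of $\alpha$ is inactive.* By Lemma 4.3(2), $A$ is nonnegative and nondecreasing. Since $bD=\int_0^\zeta AD^2$, $D\to1$ and $\zeta=-\ln(1-m^2)$, we have
$$\lim_{\zeta\to\infty}A=\lim_{\zeta\to\infty}\frac b\zeta=\lim_{j\to\infty}(j+1)c_j=\lim_{q\to1}\frac\beta\pi=1-Q .$$
Now $Q\ge a_*>\delta$, because $\alpha\geq\delta$ everywhere and $\alpha=1$ for $\zeta\ge L$. So $\alpha=\delta+A<1$ on $(0,L)$.

*Step 4: $\lambda=1$.* By Step 3, (4.4) holds on $(0,L)$. Since $D\ge m$, it gives $\operatorname{Im}H(\rho)\ge c\delta\rho$ for $0<\rho<1$. The Poisson integral then yields
$$\operatorname{Im}H(i\nu)\ge c\delta\nu\ln(1/\nu).$$
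We compare this with (4.5) at one sufficiently small $\nu=\nu(\delta)$. The result is $D(0)\ge\epsilon_0(\delta)>0$, with $\epsilon_0$ independent of $\epsilon$.

Fix $\epsilon<\epsilon_0$. If $\lambda<1$, the definition of $\lambda$ would give $D(0)=\epsilon$. So $\lambda=1$.

It remains to prove (4.3). On the axis we now have $\operatorname{Im}X=\pi Q/D\ge\pi Qq$, and on the free side $a\le Q$. We differentiate (4.6) and keep only the contribution of the axis:
$$-\frac d{d\xi}\operatorname{Re}Z\ge\frac{\sqrt\xi}{\pi a}\int_{-\infty}^{-1}\frac{\operatorname{Im}H(\rho)\,d\rho}{(\rho+\xi)^2}\ge\sqrt\xi\int_1^\infty(1-\nu^{-1})\nu^{-5/2}d\nu=\frac4{15}\sqrt\xi .\qquad∎$$

## 5 Existence for the full system

### 5.1 Removing the regularisation

**Proposition 5.1 (Solution on the strip).** *System 2.3 has a solution with $Q=1$ and $1/\pi\le a_*<1$. It satisfies $\eta>0$, $c_1>0$, $\operatorname{Re}D>0$ in $S$, and (4.3).*

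*Proof.* Take the pair of Proposition 4.4 with $L\ge2$ and $\delta=L^{-3}$. Dividing $\alpha$ by $Q$ divides $a$, $\beta$, $b$ and $A$ by $Q$, and leaves $Z$ unchanged. So we may assume that $Q=1$. Then $\alpha$ equals a constant $\alpha_L$ for $\zeta\ge L$, and
$$\alpha=L^{-3}\alpha_L+A\quad\text{on }(0,L).$$
All constants below are independent of $L$.

*Step 1: bounds downstream.* On the axis $a\le a_*\sqrt\xi$ and $1/D\ge\sqrt q$. Hence
$$\tfrac12=\langle\sqrt q\rangle\le\langle1/D\rangle=\langle a\rangle\le a_*\langle(1-q)^{-1/2}\rangle=\tfrac\pi2a_* .$$
So $1/\pi\le a_*\le1$, and Lemma 4.1(3) gives $\eta\le\pi(\pi-1)\xi$. Evaluating (2.4) at $r=-1$ also gives
$$\int_0^\infty\alpha\,e^{-\zeta/2}\,d\zeta\le\pi a_*\le\pi.\tag{5.1}$$

*Step 2: a bound upstream.* Extend $\alpha$ by zero to $\zeta<0$. Since $D\le1$ and $b,b',D'\ge0$ on the wall, we have $\alpha\ge A\ge b'$ on $(0,L)$.

Now $b'$ is the inward normal derivative of $\operatorname{Im}b$. This harmonic function is at least $\pi(a-1)$ on the axis and at least $-\pi$ on the free side. Also, $\operatorname{Re}a$ is positive and has zero normal derivative on the axis. With the kernels (A.1), we obtain
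$$\alpha\ge\pi P*a|_{\rm axis}-2\ge\pi P*P_1*\alpha-2\qquad\text{on }[1,L).$$

The kernel $P_2=\pi P*P_1$ is an even probability density of size $O(e^{-|\zeta|/2})$. Let
$$G(\zeta)=\int_{|\zeta|}^\infty(\nu-|\zeta|)P_2(\nu)\,d\nu .$$
Then $G>0$, both $G$ and $G'$ are $O(e^{-|\zeta|/2})$, and
$$(G*\alpha)''=P_2*\alpha-\alpha\le2\qquad\text{on }[1,L).$$
By (5.1), $G*\alpha$ and its derivative are bounded at $\zeta=1$. So $G*\alpha\le C\zeta^2$ on $[1,L]$. Since $\alpha$ is nondecreasing, $G*\alpha\ge c\alpha$. Therefore
$$\alpha\le C(1+\zeta^2)\ \text{ on the whole wall},\qquad L^{-3}\alpha_L\le C/L .$$

*Step 3: the limit.* Let $L\to\infty$ along a sequence such that $\alpha$ converges almost everywhere and $\eta$ converges weakly. By Steps 1 and 2, dominated convergence applies in (2.4) and (2.5). The limit pair is admissible, with $Q=1$ and $a_*\ge1/\pi$.

The quotients $-\operatorname{Im}b/a$ converge with all derivatives on compact parts of the free side. The functions $A$ do so on the wall, because $D\ge m$. So the limit solves (2.6). The monotonicity of $\beta/q$, the inequality (4.3) and the inequality $\operatorname{Re}D\ge0$ pass to the limit. The last is again strict.

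If $\beta\equiv0$, then $b\equiv0$ and $\alpha\equiv0$, which contradicts $a_*\ge1/\pi$. So Lemma 4.3(1) gives $\eta>0$ and $c_1>0$. Finally, $0<\eta\le\pi(1/a_*-1)\xi$ shows that $a_*<1$. ∎

### 5.2 Proof of Theorem 1.1

Take the solution of Proposition 5.1, and define $\Phi$ and $W$ by (2.7).

*Step 1: the fluid domain.* By (2.5) and (2.6), the functions $\beta$, $\eta$ and $\alpha$ are real-analytic. So $a$, $b$ and $Z$ extend analytically across $\partial S\setminus\{0\}$.

Near the lip, $\operatorname{Im}b$ is $\xi^{3/2}$ times an analytic function. By Lemma 4.1(1), $a\ge a_*\sqrt\xi$ and $0\le\xi a_\xi\le a/2$. Hence $\eta$ is Lipschitz in $\xi$ near $0$, and $Z$ is continuous on $\overline S$.

We have $\operatorname{Re}Z'>0$ on $\overline S\setminus\{0\}$, using (4.3) on the free side. Integrating along segments shows that $Z$ is injective on $\overline S$. The image of the free side is an analytic graph $y=-h(x)$ with $h>0$.

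Upstream, $Z-\zeta$ tends to a constant. Downstream, $D$ tends to a positive constant by Step 2 below. So $Z$ maps $S$ onto $\Omega\cap\{y<\pi\}$, and Subsection 2.2 gives a symmetric solution of (1.1).

*Step 2: the flow downstream.* As $\operatorname{Re}\zeta\to-\infty$, we have $a\to a_*$ exponentially, and $\operatorname{Im}b$ is bounded. Since $b$ is imaginary on the free side, reflection bounds all its derivatives there. This bounds in turn all derivatives of $\eta$, of $D$, of $\beta$ and of $b$ for $\operatorname{Re}\zeta\le-1$, up to the boundary. In particular $b$ is bounded there.

Consider any limit of translates towards $-\infty$. It is defined on the whole strip. Let $d=1+\eta/\pi$ be its relative width, a bounded function with $d\ge1$. By (A.1), $D=\pi P*d$ on the axis. On the free side $\operatorname{Im}b$ has zero normal derivative, and so $-a_*\eta=P_1*\beta$. Together these give
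$$a_*d=P_1*\frac1{\pi P*d}.\tag{5.2}$$

Let $d_+$ and $d_-$ be the supremum and infimum of $d$. Both $P_1$ and $\pi P$ are positive probability densities. So (5.2) gives $a_*d_+\le1/d_-$ and $a_*d_-\ge1/d_+$, that is, $a_*d_+d_-=1$.

A further limit of translates gives a solution $\tilde d$ of (5.2) with $d_-\le\tilde d\le d_+$ and $\tilde d(0)=d_+$. Evaluating (5.2) at $0$ forces $\tilde d\equiv d_-$. Thus $d$ is the constant
$$\chi=a_*^{-1/2}\in(1,\sqrt\pi].$$

This holds for every limit of translates. Therefore $h\to\pi(\chi-1)$ and $D\to\chi$, while $D'\to0$ and $b'\to0$. It follows that $\Phi\to a_*\chi=1/\chi$, $\Phi_z\to0$ and $W_z=b'+bD'/D\to0$. By (2.1), this is the second line of (1.2).

*Step 3: the flow upstream.* As $\operatorname{Re}\zeta\to+\infty$, we have $D\to1$ exponentially and $\operatorname{Im}b=O(|\zeta|^2)$. Reflection across the wall gives polynomial bounds on the derivatives of $b$ there, and hence on those of $\alpha$. These give polynomial bounds on $a$, $\beta$, $b$ and their derivatives up to the boundary.

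Let $\mathbf v$ be the difference between $\mathbf u$ and the Poiseuille flow in (1.2). It is a Stokes flow of polynomial growth with zero flux, and it vanishes on both walls. We apply the usual Saint-Venant argument [Ga, Chapter VI]. Testing with the curl of a cut-off of its stream function, and using Poincaré's inequality across the channel, gives
$$\int_{R_1+1<x<R_2}|\nabla\mathbf v|^2\le C\int_{R_1<x<R_1+1}|\nabla\mathbf v|^2+C\int_{R_2<x<R_2+1}|\nabla\mathbf v|^2 .$$
So the Dirichlet integral over $\{1<x<R\}$ either stays bounded or grows exponentially. The second case is excluded. Letting $R_2\to\infty$ then gives exponential decay of the tail. Local regularity yields the first line of (1.2).

*Step 4: the lip.* We apply Section 3 with $w=\zeta$. The image of a small half-disc is a Jordan domain in the sector $\{0<\arg z<3\pi/2\}$. The functions $\Phi$ and $W$ are tempered, because $a$ and $D$ have positive real part and $b$ is bounded near the lip.

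We have $W/Z'=b\sim c_1\zeta^{3/2}$ with $c_1>0$, so $\kappa=\frac12$. In case (b) of Proposition 3.3, the function $a=\Phi/Z'$ would be unbounded on the free side. But $a\le a_*$ there. So case (c) holds, with $k=1$.

On the free surface $\Phi=aD$ is asymptotically real and positive. With $\mathbf u=-\Phi$ and $p=2\operatorname{Re}\Phi_z$, (3.6) gives part 3 of the theorem. It also gives the square integrability in part 1. ∎

## Appendix A: Classical facts

**Kernels on the strip.** Let
$$P(t)=\frac1{4\pi\cosh^2(t/2)},\qquad P_1(t)=\frac1{2\pi\cosh(t/2)},\qquad\int\pi P=\int P_1=1.\tag{A.1}$$
Consider a bounded harmonic function on a strip of width $\pi$, with boundary values $f$ on one side.

- If it vanishes on the other side, its inward normal derivative there is $P*f$. Values on that side away from the point of evaluation contribute through the kernel $1/(4\pi\sinh^2(t/2))$.
- If its normal derivative vanishes on the other side, its values there are $P_1*f$.

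**The Herglotz representation** [Du, Chapter 1]. A function that is holomorphic with positive real part on $\operatorname{Re}m>0$, and real on the positive axis, has the form
$$\int_{[0,\infty]}\frac{(1+\sigma)\,m}{m^2+\sigma}\,d\varpi(\sigma)\tag{A.2}$$
for a finite positive measure $\varpi$.

**Hardy classes** [Du, Chapters 3–4]. We transfer the classes $\mathcal H^p$ from the disc by conformal mapping.

- A holomorphic function with bounded real or imaginary part lies in $\mathcal H^p$ for all $p<\infty$.
- The function $(-r)^{-1/2}$ lies in $\mathcal H^p$ for $p<2$.
- A function in $\mathcal H^1$ is the Poisson integral of its boundary values.

**Lemma A.1 (Reflection).** *Let $f$ be tempered in an upper half-disc, and suppose that $\operatorname{Im}f$ tends to zero on the real axis away from $0$. Then $f$ extends meromorphically to a neighbourhood of $0$.*

*Proof.* By reflection, $f$ extends to a punctured disc, with $|f|\le C|\operatorname{Im}w|^{-j}$. On $|w|=\rho$ we have $|w^2-\rho^2|=2\rho|\operatorname{Im}w|$. So $(w^2-\rho^2)^j(w^2-4\rho^2)^jf$ is $O(\rho^{3j})$ on the boundary of the annulus $\rho<|w|<2\rho$. The maximum principle gives $|f|\le C\rho^{-j}$ on $|w|=3\rho/2$. ∎
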